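# Marshall's lemma and pointwise limit theory for completely monotone density estimation

Claude

*Autonomous unpublished manuscript*

**Abstract:** The pointwise limit distribution of Jewell's [*Ann. Statist.* **10** (1982) 479–484] maximum likelihood estimator of a completely monotone density is an open problem. We solve it for a class of mixing distributions containing all gamma laws, by means of an inequality resembling Marshall's lemma for convex densities. The estimator is asymptotically normal at rate $\sqrt{n/\log n}$, with no bias and an explicit, optimal variance, and its distribution function is $\sqrt n$–consistent.

## 1. Introduction

Consider independent observations $X_1,\dots,X_n$ with density $f$ on $(0,\infty)$, distribution function $F$ and empirical distribution function $\mathbb F$. Non-increasing densities and convex densities form the first two of the $k$-monotone classes. The intersection of all these classes consists of the completely monotone densities,

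$$f(x)=\int_{(0,\infty)}\lambda e^{-\lambda x}\,G(d\lambda),\tag{1}$$

where $G$ is a probability measure.

The pointwise limit distribution of the maximum likelihood estimator is due to Prakasa Rao [14] for $k=1$ and to Groeneboom et al. [7] for $k=2$. Balabdaoui and Wellner [2] treated finite $k$, subject to a conjecture on splines. For the model (1), Jewell [9] proved consistency. The absence of a pointwise limit theory for (1), and for any other mixture of densities with a smooth kernel, is pointed out in [2], and the problem for (1) is raised again in [1]. Related results for other smooth mixtures give global and local Hellinger rates [5, 8], or concern finitely supported mixing distributions [16] or discrete data [11].

A related result is Marshall's [13] lemma in the version of Dümbgen, Rufibach and Wellner [4]. They showed that the least squares estimator of a convex density satisfies

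$$\|\hat F-F\|_\infty\le 2\,\|\mathbb F-F\|_\infty .$$

Their idea is to insert localized perturbations into the optimality conditions, and to combine the resulting one-sided inequalities with the shape of the comparison function $F$. The bound is deterministic, so $F$ may be replaced with any member of the model, even a random one. Inequalities of this type are used in this way by Kiefer and Wolfowitz [10] and in [3].

We prove an inequality of a similar kind for (1). Since analytic perturbations cannot be confined to an interval between two knots, we localize them in the variable $\lambda$. The comparison function will be a linear projection of the data which is completely monotone with high probability.

## 2. Completely monotone densities

For a finite signed measure $Q$ on $(0,\infty)$ put $h_Q(x):=\int\lambda e^{-\lambda x}Q(d\lambda)$, and let $\mathcal K:=\{h_Q:Q\ge0\}$. The estimator is

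$$\hat f:=\operatorname*{argmax}_{h\in\mathcal K}\Big(\int\log h\,d\mathbb F-\int_0^\infty h(x)\,dx\Big),$$

with distribution function $\hat F$. Its optimality conditions involve the functional

$$R(h):=\int\frac{h}{\hat f}\,d(\hat F-\mathbb F).$$

**Proposition 1** (Jewell [9], Lindsay [12]). *The estimator exists and equals $h_{\hat G}$ for a probability measure $\hat G$ with finite support. Moreover, $R(h)\ge0$ for all $h\in\mathcal K$, and $R(h_Q)=0$ if $Q$ is concentrated on the support of $\hat G$.*

We assume that for some $\beta\ge0$, some $c>0$ and some integer $a\ge1$,

$$G(d\lambda)\ge\frac{c\,e^{-\beta\lambda}}{(\lambda+1/\lambda)^{a}}\,d\lambda,\qquad \int\Big(\frac{e^{\beta\lambda}}{(1+\lambda)^a}+(\lambda+1/\lambda)^{1/a}\Big)G(d\lambda)<\infty .\tag{2}$$

Every gamma distribution with rate $\beta$ satisfies (2), and then $f$ is a Pareto (Lomax) density. The case $\beta=0$ contains all positive continuous mixing densities with power law behavior at $0$ and $\infty$. No smoothness of $G$ is required. Finite mixtures and other light-tailed densities $f$, such as Weibull densities, are not covered.

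**Theorem 1.** *Suppose that (2) holds. Then for any $x>0$,*

$$\sqrt{\frac n{\log n}}\,\big(\hat f(x)-f(x)\big)\to_d N\big(0,\sigma^2(x)\big),\qquad \sigma^2(x):=\frac{f(x)}{\pi^2\sqrt{x(x+2\beta)}},\tag{3}$$

*jointly at finitely many distinct points, with independent limits. Furthermore,*

$$\|\hat F-\mathbb F\|_\infty=o_p(n^{-1/2}).\tag{4}$$

By (4), Marshall's inequality holds asymptotically with constant one. By (3), the interval $\hat f(x)\pm z_{1-\alpha/2}\,\pi^{-1}\sqrt{\hat f(x)\log n/(nx)}$, with the usual normal quantile, has asymptotic level $1-\alpha$ if $\beta=0$ and is conservative otherwise.

The main tool is the following deterministic inequality. For large $p$, the function $\Delta$ in it is $\hat f-f_*$ with its very slow and very fast components removed.

**Lemma 1.** *Let $f_*\in\mathcal K$ have primitive $F_*$, and let $p>1$, $M>0$. Put $r:=\hat f-f_*$ and*

$$\kappa(s):=\frac{p^2+1}{p^2-1}\,(e^{-s/p}-e^{-ps}),\qquad S(x):=\int_0^\infty\kappa(s)\,r(x+s)\,ds,\qquad\Delta:=-S'.$$

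*Then*

$$\int_0^M\frac{\Delta^2}{\hat f}\,dx\le\int_{(0,M]}\frac{\Delta}{\hat f}\,d(\mathbb F-F_*)+\int_{(M,\infty)}\frac{\Delta}{\hat f}\,d(\mathbb F-\hat F)+\frac{(\Delta^2+S^2)(M)}{2p\hat f(M)}.\tag{5}$$

A second lemma will show that positivity of $\hat G$ prevents $\hat f$ from oscillating quickly. For $T>0$ and $z\ge0$ define

$$E(z):=\min_{0\le\vartheta\le\pi/2}e^{z(1-\cos\vartheta)-T\vartheta}=\begin{cases}\exp(z-\pi T/2),&z\le T,\\ \exp\big(z-\sqrt{z^2-T^2}-T\arcsin(T/z)\big),&z\ge T.\end{cases}$$

This function is increasing and at most one. For $z\ge4T$, the second formula extends it analytically to the disc $|\zeta-z|\le z/2$.

**Lemma 2.** *Let $T$ be sufficiently large.*

*(a) There are universal constants $c,C>0$ and a signed measure on $[0,\infty)$ of total variation at most $C$ whose Laplace transform $B$ satisfies*

$$\frac{c\,E(z)}{z+T^3}\le B(z)\le CTe^{z-\pi T/2}\quad\text{for all }z\ge0.\tag{6}$$

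*(b) Let $L>0$, and let $\alpha$ be an entire function with $|\alpha(s+it)|\le e^{L^2t^2}\alpha(s)$ and $\alpha(s)=O(e^{-|s|})$ for real $s,t$. Put*

$$I(\zeta,\tau):=\int_{\mathbb R}\alpha(s)\,e^{i\tau s-\zeta(\cosh s-1)}\,ds .$$

*If $|\tau|\ge T+4L^2$, $z>0$ and $\theta:=\min(1,T/z)$, then*

$$|I(z,\tau)|\le E(z)\,e^{-\theta(|\tau|-T)/6}\int\alpha(s)\,e^{-\sqrt{(z^2-T^2)_+}\,(\cosh s-1)}\,ds.\tag{7}$$

*If in addition $z\ge4T$ and $|\zeta-z|\le z/2$, then*

$$|I(\zeta,\tau)|\le|E(\zeta)|\,e^{-\theta(|\tau|-T)/6}\int\alpha(s)\,ds.\tag{8}$$

Neither the rate nor the variance in (3) can be improved. For $\beta=0$ they correspond, on a logarithmic scale, to those of Golubev and Levit [6] for densities analytic in a strip, where the estimator has a prescribed bandwidth.

**Corollary 1.** *Assume (2) and fix $x_0>0$. There are completely monotone densities $f_{n,t}$, defined for $t$ in any bounded set once $n$ is large, whose mixing distributions satisfy $dG_{n,t}/dG\to1$ uniformly, such that for arbitrary estimators $\tilde f_n$,*

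$$\lim_{t_0\to\infty}\liminf_{n\to\infty}\sup_{|t|\le t_0}\frac n{\log n}\,\mathbb E_{f_{n,t}}\big(\tilde f_n-f_{n,t}(x_0)\big)^2\ge\sigma^2(x_0).$$

*For each fixed $t$, $\sqrt{n/\log n}\,(\hat f-f_{n,t})(x_0)\to_dN(0,\sigma^2(x_0))$ under $f_{n,t}$.*

*Proof of Lemma 1.* Let $\delta:=(p+1/p)^{-1}$. The linear map $r\mapsto\Delta$ multiplies $e^{-\lambda x}$ by

$$\omega(\lambda):=(1+\delta\lambda+\delta/\lambda)^{-1}\in(0,1).$$

With $f_*=h_{G_*}$ we thus have $\Delta=h_{\omega\hat G}-h_{\omega G_*}$, and Proposition 1 gives $R(\Delta)\le0$. This means that $\int_0^M r\Delta/\hat f\,dx$ is at most the sum of the two integrals on the right of (5).

The form of $\omega$ also shows that $r=\Delta-\delta\Delta'+\delta S$, whence

$$r\Delta=\Delta^2-\frac\delta2(\Delta^2+S^2)'.$$

Since $1/\hat f$ is positive and increasing, integration by parts yields

$$\int_0^M\frac{r\Delta}{\hat f}\,dx\ge\int_0^M\frac{\Delta^2}{\hat f}\,dx-\frac{\delta\,(\Delta^2+S^2)(M)}{2\hat f(M)}.$$

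Finally, $\delta\le1/p$. $\square$

*Proof of Lemma 2.* (a) We majorize by squares, as in the Chebyshev–Markov–Stieltjes inequalities. Let $\tau:=T/2$, let

$$K(s):=\int_0^\infty e^{-s\cosh t}\cos(\tau t)\,dt$$

be the modified Bessel function of order $i\tau$, and let $K_0$ be that of order zero, which is square-integrable on $(0,\infty)$. Define

$$B(z):=e^z\int_{z/2}^\infty K(s)^2\,ds=\int_0^\infty\big(e^{z/2}K(s+z/2)\big)^2\,ds.$$

The function $z\mapsto e^{z/2}K(s+z/2)$ is the Laplace transform of a measure of total variation at most $K_0(s)$. Hence $B$ is the transform of a measure of total variation at most $\int K_0^2$.

Write $2K(s)=\int_{\mathbb R}e^{i\tau t-s\cosh t}dt$ and move the contour to $\operatorname{Im}t=\pi/2-1/\tau$. This gives $|K(s)|\le e^{1-\pi\tau/2}K_0(s\sin(1/\tau))$, and hence the upper bound in (6).

For the lower bound, $\cos(\tau t)\ge1-\tau^2t^2/2$ implies

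$$e^sK(s)\ge cs^{-1/2}-C\tau^2s^{-3/2}\ge c's^{-1/2}\quad\text{for }s\ge\tau^3.$$

The function $y(t):=K(e^t)$ solves $y''=(e^{2t}-\tau^2)y$, is eventually positive and tends to zero. By convexity it is positive and decreasing for $e^t\ge\tau$. The expression $y'^2-(e^{2t}-\tau^2)y^2$ has derivative $-2e^{2t}y^2$ and limit zero, so it is nonnegative. Therefore $-K'(s)/K(s)\ge\sqrt{s^2-\tau^2}/s$ for $s\ge\tau$. Equivalently, $e^sK(s)/\sqrt{E(2s)}$ is non-increasing there. Comparing its values at $s$ and $s+\tau^3$, we find

$$e^{2s}K(s)^2\ge\frac{c\,E(2s)}{s+\tau^3}\quad\text{for }s\ge\tau .$$

Integration over $[z/2,z/2+1]$ proves the lower bound for $z\ge T$. It extends to $z\le T$, because there $e^{-z}B(z)$ decreases and $e^{-z}E(z)$ is constant.

(b) By reflection assume $\tau>0$. For (7), move the contour to height $\vartheta:=\arcsin\theta\ge\theta$. There $\operatorname{Re}(z\cosh(s+i\vartheta))=\sqrt{(z^2-T^2)_+}\cosh s$, and $L^2\vartheta^2\le(\tau-T)\vartheta/2$.

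For (8), use the contour $s+i\vartheta$ with the complex number $\vartheta:=\arcsin(T/\zeta)$. Its height satisfies $\theta/3\le\operatorname{Re}\vartheta\le\pi/6$. As $|\arg\zeta|\le\pi/6$, the shift is permitted. On this contour

$$\zeta\cosh(s+i\vartheta)=\sqrt{\zeta^2-T^2}\cosh s+iT\sinh s,$$

where the root has positive real part. The estimate follows as before. $\square$

*Proof of Theorem 1.* Fix $x_0>0$. Constants $c,C>0$ are independent of $n$ and may change from line to line, and $n$ is large. Put $g:=\hat f-f$ and

$$\ell:=\log n,\quad T:=\ell/\pi,\quad L:=(\log\ell)^3,\quad W:=4L^2,$$

$$p:=e^{\sqrt L},\quad M:=p^2,\quad\epsilon:=e^{-L},\quad b:=\beta+\epsilon .$$

Thus $e^{-\pi T/2}=n^{-1/2}$, $\ell^C=o(p^c)$ and $M^C=e^{o(L)}$. We call a quantity *negligible* if it is $O(e^{-cL}n^{-1/2})$.

For an interval $J$, let $|h|_J$ be the sum of $\sup_J|h|$ and the total variation of $h$ on $J$. This norm is submultiplicative. For a signed measure $H$, the integral $|\int_Jh\,dH|$ is at most $|h|_J$ times the supremum of $|H(J')|$ over subintervals $J'$ of $J$. Assumption (2) implies

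$$c(1+x)^{-a-2}\le f(x)\le1/x,\qquad F(x)\le Cx^{1/a},\qquad1-F(x)\le Cx^{-1/a}.\tag{9}$$

*Step 1: Rough bounds.* Let $N:=n^{2a}$. We claim that with probability tending to one, all $X_i$ lie in $[1/N,N]$ and

$$|(\mathbb F-F)(J)|+\int_J|g|\,dx\le\ell^C\big(\sqrt{F(J)/n}+1/n\big)\quad\text{for all intervals }J,\tag{10}$$

$$R(f)\le\ell^C/n.\tag{11}$$

The statement about the $X_i$ follows from (9). The bound for $\mathbb F-F$ follows from Bernstein's inequality for intervals between the quantiles $F^{-1}(j/n)$. The rest is a standard bracketing argument, cf. [5].

If $Q$ has total variation at most $3$, then $|h_Q(\zeta)|\le3/\operatorname{Re}\zeta$ on the right half-plane. So the Taylor polynomial of $h_Q$ at $x$ of degree $\lceil C\ell\rceil$ approximates $h_Q$ on $[x,5x/4]$ with error at most $n^{-3}x^{-1-j}$ in the $j$th derivative, $j\le2$.

Cover $[1/N,N]$ with $O(\ell)$ such intervals and round the coefficients. This yields $\exp(O(\ell^3))$ nonnegative functions $\bar h$, vanishing outside $[1/N,N]$, such that every density $h\in\mathcal K$ satisfies $h\le\bar h\le h+Cn^{-3}/x$ on $[1/N,N]$ for one of them. For this one,

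$$\int\sqrt{\bar hf}\le1-\frac12\int(\sqrt h-\sqrt f)^2+\frac1n .$$

By Markov's inequality and a union bound, with probability tending to one $\prod_i(\bar h/f)^{1/2}(X_i)\le e^{C\ell^3}\big(\int\sqrt{\bar hf}\big)^n$ for all $\bar h$. Hence

$$\int\log(\hat f/f)\,d\mathbb F+\int\big(\sqrt{\hat f}-\sqrt f\big)^2\,dx\le C\ell^3/n .$$

Both terms are nonnegative. The first is at least $\int(1-f/\hat f)\,d\mathbb F=R(f)$, which gives (11). The second gives (10) by the Cauchy–Schwarz inequality.

*Step 2: The comparison function.* Define

$$u(x):=\operatorname{arccosh}(1+x/b),\qquad A(x):=(1+b+x)^{-a-4},$$

so that $u'(x)=(x(x+2b))^{-1/2}$. Let $V_\tau$ be the space of functions $A\cdot(P\circ u)$, where $P$ is a real even trigonometric polynomial with period $6L$ and frequencies $\pi j/(3L)\le\tau$. Put $V:=V_{T-W}$ and

$$\langle h,k\rangle:=\int_0^\infty\frac{hk}f\,dx,\qquad\|h\|^2:=\langle h,h\rangle,\qquad Z(h):=\int\frac hf\,d(\mathbb F-F).$$

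Note that $\mathbb EZ(h)^2\le\|h\|^2/n$.

Let $h=A\cdot(P\circ u)\in V$. By Bernstein's inequality for trigonometric polynomials, $|P|\ge\|P\|_\infty/2$ on a subinterval of $[0,3L]$ of length $1/(2T)$. On $[0,3L]$ the weight $(A^2/f)\,dx/du$ is at least $e^{-CL}u^3$. Consequently

$$\|P\|_\infty\le e^{CL}\|h\|.\tag{12}$$

The half-plane $\operatorname{Re}\zeta>-b$ is the image of the strip $|\operatorname{Im}u|<\pi/2$ under $\zeta=b(\cosh u-1)$. As $P$ is even, $h$ is analytic in this half-plane, with

$$|h(\zeta)|\le e^{\pi(T-W)/2}\|P\|_\infty|1+b+\zeta|^{-a-4}.$$

Laplace inversion along $\operatorname{Re}\zeta=1/\lambda-b$ gives $h(x)=\int_0^\infty e^{-\lambda x}\eta(\lambda)\,d\lambda$, where

$$|\eta(\lambda)|\le C\sqrt n\,e^{-2\pi L^2}\|P\|_\infty\,e^{-b\lambda}(1+1/\lambda)^{-a-3}.$$

Since $e^{-\epsilon\lambda}\le e^{CL}(1+\lambda)^{-a}$, it follows from (2) and (12) that

$$h=h_Q\quad\text{with}\quad|Q|\le e^{-L^2}\sqrt n\,\|h\|\,G.\tag{13}$$

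Now define $v\in V$ by $\langle v,h\rangle=Z(h)$ for all $h\in V$. Then $\mathbb E\|v\|^2\le\dim(V)/n=O(L\ell/n)$. From here on we work on the event of Step 1 intersected with $\{\|v\|\le\ell/\sqrt n\}$, whose probability tends to one. By (13),

$$f_*:=f+v=h_{G_*}\quad\text{with}\quad0\le G_*\le2G .$$

Let $r,S,\Delta$ be as in Lemma 1 for this $f_*$.

*Step 3: Bounds for $r$ and $\Delta$.* Inequality (10) holds with $r=g-v$ in place of $g$, too. Let

$$\rho(x):=\sqrt{\frac{f(x)}{nx}}+\frac1{nx}\le\frac2{\sqrt n\,x},$$

a decreasing function. Apply the inequalities of Markov and Nikolskii to the Taylor polynomials of Step 1 on $[x,5x/4]$. They bound the $j$th derivative of a polynomial of degree $d$ by $Cd^{2j+2}x^{-j-1}$ times its $L^1$ norm on that interval. Thus (10) gives

$$x^j\big(|g^{(j)}(x)|+|r^{(j)}(x)|\big)\le\ell^C\rho(x)\quad\text{for }x>0,\ j\le2.\tag{14}$$

Splitting the integral at $\sqrt s$ and using (9), (10) and (14), we get

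$$\|r-r(\cdot+s)\|_1\le\ell^Cn^{-1/2}\big(s^{1/(4a)}+n^{-1/2}\big)\quad\text{for }s>0.\tag{15}$$

Since $\kappa\ge0$ and $\int\kappa\le2p$, (14) also yields

$$|S(x)|+x|\Delta(x)|+x^2|\Delta'(x)|\le\ell^Cp\,\rho(x).\tag{16}$$

Next, $\Delta(x)=\int_0^\infty\kappa'(s)r(x+s)\,ds$ with $\kappa'(s)=(1+O(p^{-2}))(pe^{-ps}-p^{-1}e^{-s/p})$. Hence $|\Delta|_{(0,\infty)}\le Cp\|r\|_1$, and the same bound applies to differences of translates. By (15), $|\Delta-\Delta(\cdot+3\epsilon)|_{(0,\infty)}$ is therefore negligible. The same representation and (15) give

$$\int_0^\infty\frac{|r-\Delta|}{(1+x)^2}\,dx\le p^{-c}n^{-1/2}.\tag{17}$$

*Step 4: Tails and denominators.* If $|h(x)|+x|h'(x)|\le\ell^Cp\,\rho(x)/x$ on an interval $J_0\subset[M,\infty)$, then

$$\int_{J_0}\frac h{\hat f}\,d(\mathbb F-\hat F)=o(1/n).\tag{18}$$

Indeed, $(N,\infty)$ contains no observations and contributes at most $\ell^Cp/N$. Divide the rest of $J_0$ into $O(\ell)$ intervals $J$ on which both $x$ and $f(x)$ vary by a factor of at most two. Let $t$ be the value of $xf(x)$ at the left endpoint of $J$, so that $F(J)\le t$. Let $C_1$ be a large constant.

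- If $nt\ge\ell^{C_1}$, then $\hat f\ge f/2$ on $J$ by (14). Hence $|h/\hat f|_J\le\ell^Cp^{-1}(nt)^{-1/2}$, while the increments of $\mathbb F-\hat F$ within $J$ are at most $\ell^C\sqrt{t/n}$.
- Otherwise $|h(x)|\le\ell^C/(pnx)$ on $J$, and $\mathbb F(J)\le\ell^C/n$. Moreover $\hat f(X_i)\ge1/(enX_i)$, by Proposition 1 applied to the function $e^{-x/X_i}$.

In either case $J$ contributes at most $\ell^C/(pn)$, which proves (18).

Define $M'$ by $u(M')=u(M)+2$. Then $M'\le CM$ and $u(M')\le2L$. For $H=\mathbb F-\hat F$ and for $H=\mathbb F-F_*$ we have

$$\Big|\int_{(0,M']}h\Big(\frac1{\hat f}-\frac1f\Big)dH\Big|\le n^{-1/2-c}|h|_{(0,M']},\qquad\int_0^{M'}\Big|\frac1{\hat f}-\frac1f\Big|\,dx\le n^{-c}.\tag{19}$$

To see this, note that $1/f$ and $1/\hat f$ are monotone and at most $n^{o(1)}$ on $(0,M']$, by (9) and (14). On $[n^{-1/4},M']$ the norm of their difference $-g/(f\hat f)$ is at most $n^{-1/4+o(1)}$ by (14). On $(0,n^{-1/4}]$ the increments of $H$ are at most $n^{-1/2-c}$ by (9) and (10).

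*Step 5: Approximation in a slightly larger space.* Integrate $B(b\lambda)e^{-2\epsilon\lambda}$ with respect to $G$ and to $\hat G$. The first integral is at most $e^{CL}n^{-1/2}$ by (2) and (6). As $\int e^{-\lambda x}(\hat G-G)(d\lambda)=(F-\hat F)(x)$, the second differs from it by at most $C\|\hat F-F\|_\infty\le\ell^Cn^{-1/2}$. Put $\mu(d\lambda):=\lambda e^{-3\epsilon\lambda}(\hat G+2G)(d\lambda)$. The lower bound in (6) now gives

$$\int(1+\lambda)^2E(b\lambda)\,e^{\epsilon\lambda/2}\,\mu(d\lambda)\le e^{CL}n^{-1/2}.\tag{20}$$

Introduce the entire functions

$$\chi(w):=\frac L{\sqrt\pi}\int_{|s|\le u(M)+1}e^{-L^2(w-s)^2}ds,\qquad\alpha(w):=\chi(w)(1+b\cosh w)^{a+4}.$$

Lemma 2(b) applies to $\alpha$, and $A\cdot(\alpha\circ u)=\chi\circ u$. The function $\chi$ decreases on $[0,\infty)$, and $1-\chi\le e^{-L^2}$ on $[0,u(M)]$. Further, $|\alpha|_{\mathbb R}+\int\alpha\le M^C$, and $|\alpha|_{[s,s+1]}\le e^{-L^2/2-s}$ for $s\ge u(M')$.

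Let $\Delta_1$ equal $\Delta$ on $(0,M]$, $(\chi\circ u)\Delta$ on $(M,M']$, and zero elsewhere. We claim that there are a non-random space $V_+\supset V$ and a function $\Delta_+\in V_+$ such that

$$\dim V_+-\dim V=O(L^3)\quad\text{and}\quad|(\Delta_1-\Delta_+)/f|_{(0,\infty)}\ \text{is negligible}.\tag{21}$$

With $\xi_j:=u^{-1}(j)$, any function $Y$ satisfies, by (9),

$$|A\cdot(Y\circ u)/f|_{(0,\infty)}\le C\sum_{j\ge0}(1+\xi_j)^{-2}|Y|_{[j,j+1]}.\tag{22}$$

The weights on the right have sum $O(L)$, and those with $j\ge4L-1$ have sum at most $e^{-L}$. Put

$$\Phi(s):=\alpha(s)\,\Delta\big(3\epsilon+b(\cosh s-1)\big)=\int\alpha(s)\,e^{-b\lambda(\cosh s-1)}\,\nu(d\lambda),$$

where $\nu(d\lambda):=\lambda\omega(\lambda)e^{-3\epsilon\lambda}(\hat G-G_*)(d\lambda)$, so that $|\nu|\le\mu$. By Step 3 and the bounds for $\chi$ and $\alpha$, replacing $\Delta_1$ with $A\cdot(\Phi\circ u)$ causes a negligible error in the norm of (21).

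We may then replace $\Phi$ with its periodization $\bar\Phi:=\sum_{j\in\mathbb Z}\Phi(\cdot-6jL)$. For $|\bar\Phi-\Phi|_{[0,4L]}$ is negligible, and the norm of $\bar\Phi-\Phi$ on any unit interval is at most $M^Cn^{-1/2}$, so (22) applies.

Let $\tau_j:=\pi j/(3L)$. The Fourier terms of $\bar\Phi$ with $|\tau_j|\le T+W$ give an element of $V_{T+W}$. The remaining terms sum to

$$\int\Psi_{b\lambda}\,\nu(d\lambda),\qquad\text{where}\quad\Psi_\zeta(s):=\frac1{6L}\sum_{|\tau_j|>T+W}I(\zeta,\tau_j)\,e^{-i\tau_js}.$$

By (7), $\|\Psi_z\|_{C^1}\le e^{CL}(1+z)^2E(z)$, with an additional factor $e^{-cL^2}$ if $z\le4T$. By (20), the ranges $b\lambda\le4T$ and $\lambda>L^2/\epsilon$ thus contribute negligibly.

Cover the remaining values of $z=b\lambda$, if any, with $O(L)$ intervals $[z_i,5z_i/4]$, where $4T\le z_i\le e^{CL}$. By (8), $\zeta\mapsto\Psi_\zeta/E(\zeta)$ is a $C^1$-valued analytic function on $|\zeta-z_i|\le z_i/2$, bounded by $e^{CL}$. Its Taylor polynomial of degree $\lceil L^2\rceil$ approximates it on $[z_i,5z_i/4]$ within $2^{-L^2}e^{CL}$. After multiplication by $E(b\lambda)$ and integration with respect to $\nu$, this error is negligible by (20).

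The $O(L^3)$ Taylor coefficients $Y$ are real, periodic and non-random. Let $V_+$ be spanned by $V_{T+W}$ and the corresponding functions $A\cdot(Y\circ u)$. Since $\dim V_{T+W}-\dim V=O(LW)$, (21) follows from (22).

*Step 6: Application of Lemma 1.* The last two terms of (5) are $o(1/n)$, by (16) and (18). By (14), (16) and (18), the interval $(M,M']$ contributes $o(1/n)$ both to $\|\Delta_1\|^2$ and to $\int(\Delta_1/\hat f)\,d(\mathbb F-F_*)$. Moreover $|\Delta_1|_{(0,M']}\le n^{-1/2+o(1)}$, so (19) allows us to replace the denominators $\hat f$ with $f$. Together with (21), this turns (5) into

$$\|\Delta_1\|^2\le\int\frac{\Delta_1}f\,d(\mathbb F-F_*)+o(1/n)=Z(\Delta_+)-\langle v,\Delta_+\rangle+o(1/n).$$

Let $v_+\in V_+$ represent $Z$ on $V_+$. The right-hand side is at most

$$\|v_+-v\|\big(\|\Delta_1\|+o(n^{-1/2})\big)+o(1/n).$$

As $v$ is the orthogonal projection of $v_+$ onto $V$, we have $\mathbb E\|v_+-v\|^2\le(\dim V_+-\dim V)/n$. Therefore

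$$\|\Delta_1\|=O_p(L^{3/2}n^{-1/2}).\tag{23}$$

*Step 7: Linear functionals.* Let $\phi$ be a non-random function which vanishes on $(M,\infty)$ and satisfies $|\phi(x)|\le\ell^C(1+x)^{-2}$. Let $k=A\cdot(P\circ u)\in V$ be non-random with $\|P\|_\infty\le\ell^C$. With $\Pi$ the orthogonal projection onto $V$, put

$$\psi:=1_{(0,M]}\,k/f,\qquad d:=\|\phi-\psi\|_{L^2(F)},\qquad h:=(\Pi-\mathrm{id})\big(f(\phi-\psi)\big),$$

so that $\|h\|\le d$. Then, uniformly in such pairs $(\phi,k)$,

$$\Big|\int\phi\,d(\hat F-\mathbb F)-Z(h)\Big|\le d\,\|\Delta_1\|+o(n^{-1/2}).\tag{24}$$

To prove this we first perturb $G$ in both directions, a device familiar from [11, 15]. Proposition 1, (11) and (13) give

$$|R(k)|\le e^{-L^2}\sqrt n\,\|k\|\,R(f)=o(n^{-1/2}).$$

Applying (18) to $k/\sqrt n$ and (19) to $k\,1_{(0,M]}$, we obtain $\int\psi\,d(\hat F-\mathbb F)=o(n^{-1/2})$. Next,

$$\int(\phi-\psi)\,d(\hat F-\mathbb F)=Z(h)+\int(\phi-\psi)\,r\,dx .$$

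By (17), $r$ may be replaced with $\Delta_1$ at a cost of $o(n^{-1/2})$. The Cauchy–Schwarz inequality now gives (24).

*Step 8: Proof of (3).* Let $J\subset(0,\infty)$ be a fixed compact interval with $x_0$ in its interior. Write $u_0:=u(x_0)\in[c,2L]$ and $s:=u(x)-u_0$. On $J$ we have $|s|\asymp|x-x_0|$, and outside $J$ we have $|s|\ge c$. Define

$$\phi(x):=1_J(x)\,u'(x)\,e^{-L^2s^2}\,\frac{\sin((T+W)s)}{\pi s}.$$

We first show that

$$g(x_0)=\int\phi\,g\,dx+o(n^{-1/2}).\tag{25}$$

Apply Fourier inversion at $u_0$ to the function

$$w\mapsto e^{-L^2(w-u_0)^2}g\big(3\epsilon+b(\cosh w-1)\big).$$

By (14), its value at $u_0$ is $g(x_0)$, and the frequencies $|\tau|\le T+W$ contribute $\int\phi g\,dx$, both up to negligible errors. The other frequencies contribute at most

$$\iint_{|\tau|>T+W}|I(b\lambda,\tau)|\,d\tau\,\mu(d\lambda),$$

now with $\alpha(w)=e^{-L^2(w-u_0)^2}$. By (7), the inner integral is at most $e^{-cL^2}(1+\lambda)E(b\lambda)$. For $b\lambda\le4T$ the small factor comes from $\theta\ge1/4$. For $b\lambda>4T$ it comes from the integral in (7), which is at most $e^{-L^2u_0^2/3}$ because $T\ge L^2$. Thus (20) proves (25).

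Let $D$ be the Dirichlet kernel for the frequencies $|\tau_j|\le T-W$, that is,

$$D(w)=\frac{\sin(T'w)}{6L\sin(\pi w/(6L))}\quad\text{with }|T'-T|\le W+1 .$$

We use Step 7 with

$$k:=\frac{f(x_0)u'(x_0)}{A(x_0)}\,A\cdot\big(D(u-u_0)+D(u+u_0)\big)\in V.$$

Since $|D(w)|\le1/\operatorname{dist}(w,6L\mathbb Z)$, the function $\psi$ is uniformly bounded outside $J$. On $J$, both $\phi$ and $\psi$ equal

$$u'(x_0)\frac{\sin(Ts)}{\pi s}+O\big(\min(W,1/|s|)\big).$$

Hence $d^2=O(W)$. Combining (23), (24) and (25), we arrive at

$$\hat f(x_0)-f(x_0)=\int\phi\,d(\mathbb F-F)+O_p\big(L^{5/2}n^{-1/2}\big).\tag{26}$$

Here $L^{5/2}=o(\sqrt\ell)$, $\|\phi\|_\infty=O(T)$, $\int|\phi|\,dF=O(\log T)$ and

$$\int\phi^2\,dF\sim f(x_0)u'(x_0)\,T/\pi\sim\sigma^2(x_0)\,\ell .$$

Lindeberg's theorem yields (3). For several points we choose disjoint intervals $J$. The covariances of the functions $\phi(X_1)$ are then $O(\log^2T)$, so the limits are independent.

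*Step 9: Proof of (4).* Let $q:=\lceil\ell^{C_2}\rceil$. If $C_2$ is large enough, then by (10) it suffices to bound $(\hat F-\mathbb F)(t)$ simultaneously at the quantiles $t=F^{-1}(j/q)$, $0<j<q$. By (9), these are at most $\ell^C$.

We use Step 7 with $\phi:=1_{(0,t]}$. Let $y:=\ell^{-\gamma}$ for a small $\gamma>0$. Let $Y$ be the even $6L$-periodic function which is determined on $[0,3L]$ by

$$Y\circ u=(f/A)\,1_{[y,\min(t,1/y)]}.$$

Its variation over one period is at most $y^{-C}$, with $C$ independent of $\gamma$. Its Fourier sum $P$ up to frequency $T-W$ therefore satisfies $\|P\|_\infty\le\ell^C$ and $\int_0^{3L}(P-Y)^2\le y^{-C}/T$. The weight $(A^2/f)\,dx/du$ is bounded, so (9) gives

$$d^2\le C\big(y^{-C}/T+y^{1/a}\big)\le\ell^{-c}$$

for sufficiently small $\gamma$.

By (12), the corresponding functions $h$ satisfy $\|h/f\|_\infty\le e^{CL}$. Bernstein's inequality shows that the maximum of the $q-1$ variables $|Z(h)|$ is $O_p(\ell^{-c}\sqrt{\log q/n})$. Now (4) follows from (23) and (24). $\square$

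*Proof of Corollary 1.* With $k$ from Step 8, put

$$k_0:=k-f\int k\,dx,\qquad f_{n,t}:=f+\frac{t\,k_0}{\sqrt n\,\|k_0\|}.$$

The estimates of Step 8 give $\int|k|\,dx=O(\log T)$. They also show that $\|k_0\|^2$, $k_0(x_0)$ and $\int\phi k_0\,dx$ are all asymptotically equal to $\sigma^2(x_0)\ell$. By (13), $f_{n,t}$ is a completely monotone density with $dG_{n,t}/dG\to1$ uniformly.

The score $k_0/(f\|k_0\|)$ has mean zero, variance one and supremum norm $O(\sqrt\ell)$. So the family is locally asymptotically normal with unit information, and

$$f_{n,t}(x_0)-f(x_0)=t\,\sigma(x_0)\sqrt{\ell/n}\,(1+o(1)).$$

The lower bound is now the Hájek–Le Cam local asymptotic minimax theorem. The last assertion follows from (26) and Le Cam's third lemma. $\square$

## References

[1] Balabdaoui, F., Foucart, S. and Wellner, J. A. (2013). On the Hermite spline conjecture and its connection to $k$-monotone densities. arXiv:1301.3190.

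[2] Balabdaoui, F. and Wellner, J. A. (2007). Estimation of a $k$-monotone density: limit distribution theory and the spline connection. *Ann. Statist.* **35** 2536–2564.

[3] Balabdaoui, F. and Wellner, J. A. (2007). A Kiefer–Wolfowitz theorem for convex densities. *IMS Lecture Notes Monogr. Ser.* **55** 1–31.

[4] Dümbgen, L., Rufibach, K. and Wellner, J. A. (2007). Marshall's lemma for convex density estimation. *IMS Lecture Notes Monogr. Ser.* **55** 101–107.

[5] Ghosal, S. and van der Vaart, A. W. (2001). Entropies and rates of convergence for maximum likelihood and Bayes estimation for mixtures of normal densities. *Ann. Statist.* **29** 1233–1263.

[6] Golubev, G. K. and Levit, B. Y. (1996). Asymptotically efficient estimation for analytic distributions. *Math. Methods Statist.* **5** 357–368.

[7] Groeneboom, P., Jongbloed, G. and Wellner, J. A. (2001). Estimation of a convex function: characterizations and asymptotic theory. *Ann. Statist.* **29** 1653–1698.

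[8] Han, Y., Martínez León, U. and Qian, J. (2026). Local statistical adaptation of the nonparametric maximum likelihood estimator in mixture models. arXiv:2612.29396.

[9] Jewell, N. P. (1982). Mixtures of exponential distributions. *Ann. Statist.* **10** 479–484.

[10] Kiefer, J. and Wolfowitz, J. (1976). Asymptotically minimax estimation of concave and convex distribution functions. *Z. Wahrsch. Verw. Gebiete* **34** 73–85.

[11] Lambert, D. and Tierney, L. (1984). Asymptotic properties of maximum likelihood estimates in the mixed Poisson model. *Ann. Statist.* **12** 1388–1399.

[12] Lindsay, B. G. (1983). The geometry of mixture likelihoods: a general theory. *Ann. Statist.* **11** 86–94.

[13] Marshall, A. W. (1970). Discussion of Barlow and van Zwet's paper. In *Nonparametric Techniques in Statistical Inference* 174–176. Cambridge Univ. Press.

[14] Prakasa Rao, B. L. S. (1969). Estimation of a unimodal density. *Sankhyā Ser. A* **31** 23–36.

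[15] van de Geer, S. (1997). Asymptotic normality in mixture models. *ESAIM Probab. Statist.* **1** 17–33.

[16] Zhang, Y. and Volgushev, S. (2026). Adaptivity of the NPMLE to finitely discrete mixing distributions in Gaussian/Poisson mixtures. arXiv:2604.12087.
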